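# Recovering a Lipschitz metric and an arbitrary local perturbation from fractional exterior data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the weighted Laplacian of a complete manifold with a locally Lipschitz metric, and let $s>0$ be a non-integer. We prove that partial exterior data for $L^s+P$ determine the manifold, the metric, the measure and the perturbation $P$, up to isometry. There is no assumption on curvature or on the geometry at infinity, and $P$ need not be symmetric or of lower order. In particular, the exterior data of $(-\nabla\cdot A\nabla)^s+q$ determine a Lipschitz matrix $A$ and a bounded potential $q$, up to a change of variables. As part of the proof we solve Gel'fand's inverse problem for Lipschitz metrics without curvature bounds.

## 1. Introduction

### 1.1. Setting

A *geometry* $(M,g,\mu)$ consists of a connected smooth $n$-manifold without boundary, a locally Lipschitz Riemannian metric whose distance $d$ is complete, and a measure with positive locally Lipschitz density $\rho$. Let $L\ge0$ be the self-adjoint operator on $L^2(M,\mu)$ given by the closure of the form $\int|du|_g^2\,d\mu$ on $C_c^\infty(M)$. In coordinates,
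$$L=-\rho^{-1}\partial_i(\rho g^{ik}\partial_k).$$
Examples are $-\Delta_g$, and $-\nabla\cdot A\nabla$ on $\mathbb R^n$, for which $g=A^{-1}$ and $\mu=dx$.

Put $\mathcal H^\sigma=\operatorname{Dom}(1+L)^{\sigma/2}$. For an open set $Z$, let $\mathcal D(Z)$ be the space of functions in $\bigcap_\sigma\mathcal H^\sigma$ with compact support in $Z$. For smooth geometries, $\mathcal D(Z)=C_c^\infty(Z)$.

Fix $s\in(0,\infty)\setminus\mathbb N$ and $\sigma\ge s$. Let $\Omega\subset M$ be open and let $X$ be the closure of $\mathcal D(\Omega)$ in $\mathcal H^\sigma$. For relatively compact $\Omega$, this is the usual space $\widetilde H^\sigma(\Omega)$ if $\sigma\le2$ or if the geometry is smooth. A *perturbation* is a bounded operator $P$ from $X$ to its antidual $X^*$. We assume only that the forward problem is well posed:
$$L^s+P:X\to X^*\quad\text{is invertible.}\tag{1}$$

For $f\in\mathcal D(M\setminus\overline\Omega)$, the solution with exterior value $f$ is $u_f=f+v$, where $v\in X$ solves $(L^s+P)v=-L^sf$ in $X^*$. The exterior Dirichlet-to-Neumann (DN) map $\Lambda f=L^su_f|_{M\setminus\overline\Omega}$ is defined by
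$$\langle\Lambda f,h\rangle=\langle u_f,L^sh\rangle,\qquad h\in\mathcal D(M\setminus\overline\Omega).$$

In the following examples, with $\Omega$ relatively compact, (1) is the usual assumption that $0$ is not a Dirichlet eigenvalue:

- $\sigma=s$ and $P=q\in L^\infty(\Omega;\mathbb C)$.
- $\sigma=s$, the geometry is smooth, and $P$ is a differential operator of order less than $2s$ with rough coefficients as in [CMRU].
- $s<\sigma=1$ and $P$ is a uniformly elliptic second order operator in divergence form with bounded measurable coefficients.

### 1.2. Results

**Theorem 1.** *Let $(M_j,g_j,\mu_j,\Omega_j,P_j)$, $j=1,2$, satisfy (1), with the same $s$ and $\sigma$. Let $O$ be a common open subset of $M_1$ and $M_2$ on which $g_1=g_2$ and $\mu_1=\mu_2$. Let $W,W'\subset O$ be nonempty open sets disjoint from $\Omega_1$ and $\Omega_2$. Assume that $O$ is connected or that $W=W'=O$. If*
$$\langle\Lambda_1f,h\rangle=\langle\Lambda_2f,h\rangle\qquad\text{for all } f\in\mathcal D(W),\ h\in\mathcal D(W'),$$
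*then there is a $C^1$ diffeomorphism $\Phi:M_1\to M_2$ with*
$$\Phi|_O=\mathrm{id},\qquad\Phi^*g_2=g_1,\qquad\Phi^*\mu_2=\mu_1.\tag{2}$$
*Moreover $\Phi(\overline\Omega_1)=\overline\Omega_2$, $\Phi^*X_2=X_1$, and*
$$\langle P_1\Phi^*u,\Phi^*v\rangle=\langle P_2u,v\rangle\qquad\text{for all }u,v\in X_2.$$
*If the geometries are smooth, so is $\Phi$.*

Any such $\Phi$ preserves the data, so the conclusion is optimal. The sets $W$ and $W'$ may be disjoint. In that case the connectedness of $O$ cannot be dropped (Remark 9).

**Corollary 2.** *Let $0<s<1$. For $j=1,2$, let $A_j$ be a bounded, uniformly elliptic, locally Lipschitz, real symmetric matrix field on $\mathbb R^n$. Let $\Omega_j$ be bounded and open, let $q_j\in L^\infty(\Omega_j;\mathbb C)$, and suppose that $0$ is not a Dirichlet eigenvalue of $(-\nabla\cdot A_j\nabla)^s+q_j$ in $\Omega_j$. Let $W,W'$ be nonempty open sets disjoint from $\Omega_1\cup\Omega_2$. Assume one of the following:*

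1. *$W=W'=:O$;*
2. *$W\cup W'$ lies in a connected open set $O$ on which $A_1=A_2$.*

*If $\Lambda_1f=\Lambda_2f$ on $W'$ for all $f\in C_c^\infty(W)$, then there is a volume-preserving $C^1$ diffeomorphism $\Phi$ of $\mathbb R^n$, equal to the identity on $O$, with*
$$A_2\circ\Phi=D\Phi\,A_1\,D\Phi^T,\qquad\Phi(\overline\Omega_1)=\overline\Omega_2,\qquad q_2\circ\Phi=q_1\ \text{a.e.}$$

In case 1 the matrix is not assumed to be known anywhere.

**Theorem 3 (Gel'fand's problem).** *Let two geometries have a common nonempty open subset $O$. If their heat kernels agree on $(0,\infty)\times O\times O$, then there is a $C^1$ diffeomorphism $\Phi:M_1\to M_2$ satisfying (2). It is smooth if the geometries are.*

### 1.3. Previous results and what is new

*Known geometry.* Ghosh, Salo and Uhlmann [GSU] recovered $q$ for $(-\Delta)^s+q$. Ghosh, Lin and Xiao [GLX] allowed a known smooth matrix $A$. Covi, Mönkkönen, Railo and Uhlmann [CMRU] recovered a differential operator $P$ of order less than $2s$ from the data of $(-\Delta)^s+P$.

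*No perturbation.* For $P=0$ and $0<s<1$, smooth metrics were recovered on closed manifolds in [F, FGKU] and on complete manifolds in [CO]. Exterior data were treated in [FGKRSU], for smooth metrics on $\mathbb R^n$ that are Euclidean outside a compact set. A reduction to the local Calderón problem is given in [CGRU].

*Both unknown.* Feizmohammadi, Krupchyk and Uhlmann recovered a metric and a potential under geometric hypotheses in [FKU1], and removed those hypotheses in [FKU2]. The latter is the best previous result. It concerns closed manifolds, smooth metrics, smooth complex potentials and $0<s<1$. It uses Cauchy data sets and so does not need (1). That paper also announces a forthcoming treatment of the fractional Schrödinger operator with Euclidean exterior data. I have not seen that work and claim no priority for the smooth Euclidean Schrödinger case.

*Gel'fand's problem.* The smooth case rests on the work of Belishev–Kurylev [BK] and Tataru [T]; see [HLOS] for complete manifolds. Metrics in the Zygmund class $C^2_*$ were treated in [AKKLT]. Honda and Lu [HL] reached Lipschitz metrics on compact spaces with a synthetic lower Ricci bound, which prevents geodesics from branching. They also allow singular spaces, which are not considered here.

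Theorem 1 goes beyond [FKU2] and [FGKRSU] in four ways:

- The metric is only locally Lipschitz. To my knowledge this is new for anisotropic metrics in dimension $n\ge3$ even when $P=0$.
- The manifold is any complete one, with unknown geometry at infinity.
- The perturbation may be rough, non-symmetric and of any order for which (1) holds.
- Every non-integer $s>0$ is allowed.

Theorem 3 removes both the curvature bound and compactness from the manifold case of [HL]. Lipschitz regularity is the limit of the method, since unique continuation fails for Hölder coefficients when $n\geq3$ [M].

### 1.4. Method

The key idea of [CMRU], following [GSU], is that the difference of two DN maps is bilinear in a solution and an adjoint solution. Fractional unique continuation, applied in each slot through Runge approximation, then recovers the whole bilinear form of $P$.

Our argument also has two slots, but compares two *different* geometries. An additional, purely geometric term appears. We continue both slots to complex powers of $L$ and find that the two terms grow at different rates in the imaginary direction. Each must therefore vanish.

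Applying powers of $L$ to the source and interpolating in the exponent are ideas from [F, FGKU, FKU1]. A comparison principle is also used twice, in a different way, in [FKU2]. For Theorem 3 we treat distance functions as operators, as in Belishev's algebra of eikonals [BD]. We extend the isometry in small steps, so branching geodesics cause no difficulty.

## 2. Waves on a Lipschitz geometry

Write $C(t)=\cos(t\sqrt L)$ and $B(Z,T)=\{x:d(x,Z)<T\}$. We regard $L^2(Z)$ as a subspace of $L^2(M)$.

We use three standard facts about elliptic operators with Lipschitz coefficients:

- $H^2_{\rm comp}\subset\mathcal H^2\subset H^2_{\rm loc}$.
- If $u\in H^2_{\rm loc}$ and $Lu$ is locally bounded, then $u\in C^1$.
- If $u\in H^2_{\rm loc}$ solves $(L+\lambda)u=0$ on a connected open set and vanishes on a nonempty open subset, then $u=0$ [H, §17.2].

We also need Tataru's theorem for Lipschitz metrics. Such a version is used in [HL] as well, and Section 6 gives a full proof.

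**Proposition 4.** *Let $w\in H^2_{\rm loc}$ solve $(\partial_t^2+L)w=0$ near $z_0\in\mathbb R\times M$. Let $\psi$ be smooth and real near $z_0$, with $|\partial_t\psi|<|d_x\psi|_g$ at $z_0$. If $w=0$ on $\{\psi>\psi(z_0)\}$ near $z_0$, then $z_0\notin\operatorname{supp}w$.*

**Lemma 5.** *Let $Z\subset M$ be open and nonempty.*

*(a) $\operatorname{supp}C(t)f\subset\{d(\cdot,\operatorname{supp}f)\le|t|\}$.*

*(b) $\mathcal D(Z)$ is invariant under $L$ and dense in $L^2(Z)$.*

*(c) If two geometries agree on $Z$, they have the same space $\mathcal D(Z)$. For $f$ in this space, $C_1(t)f=C_2(t)f$ for small $|t|$.*

*(d) The closed span of $\{C(t)f:f\in L^2(Z),\ |t|<T\}$ is $L^2(B(Z,T))$.*

*Proof.* (a) By approximation, take $f\in C_c^\infty$. Put $w=C(t)f$ and $\psi=\min(d(\cdot,\operatorname{supp}f),R)$. The energy
$$E(t)=\int e^{\tau\psi}\big(|\partial_tw|^2+|dw|_g^2\big)\,d\mu$$
satisfies $|E'|\le\tau E$, and $E(0)$ does not depend on $\tau$. Letting $\tau\to\infty$ gives $\partial_tw=0$, hence $w=0$, where $\psi>|t|$. Now let $R\to\infty$.

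(b) Invariance follows from locality. Let $J_\varepsilon=\int\chi_\varepsilon(t)C(t)\,dt$, where $\chi_\varepsilon$ is a standard even mollifier supported in $(-\varepsilon,\varepsilon)$. This operator maps $L^2$ into every $\mathcal H^\sigma$ and enlarges supports by at most $\varepsilon$. It tends strongly to the identity in every $\mathcal H^\sigma$. This proves (b). It also shows that $\mathcal D(Z)$ and $C_c^\infty(Z)$ have the same closure in $\mathcal H^2$.

(c) The operators $L_1$ and $L_2$ agree on $H^2_{\rm comp}(Z)$, which gives the first claim. For small $|t|$, the function $C_1(t)f$ has compact support in $Z$. It therefore solves the Cauchy problem for $\partial_t^2+L_2$, whose solution is unique.

(d) One inclusion follows from (a). For the other, let $u$ be orthogonal to the span. Then $w=C(t)J_\varepsilon u$ is an $H^2_{\rm loc}$ solution that vanishes on $(-T+\varepsilon,T-\varepsilon)\times Z$. Let $\Sigma=\operatorname{supp}w$ and $\kappa>1$. We claim:

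> If $(t_0,x)\in\Sigma$ and $y\in M$, then $(t,y)\in\Sigma$ for some $t$ with $|t-t_0|\le\kappa\,d(x,y)$.

By subdividing a shortest path, it suffices to prove this for $x,y$ near a given point. Take coordinates there with $g(0)=I$. On a small ball $\{|z|\le r\}$ we have $|x-y|\le\sqrt\kappa\,d(x,y)$, and $\sqrt\kappa\,|\xi|_g>|\xi|$ for covectors $\xi\ne0$.

For $|x|,|y|<r/4$ and $0<\eta<r/4$, minimize
$$\theta(t,z)=\sqrt{(t-t_0)^2+\eta^2}+\sqrt\kappa\,|z-y|$$
over $\Sigma\cap\{|z|\le r\}$. The minimum is at most $\eta+\sqrt\kappa|x-y|$, so a minimizer $(t,z)$ has $|z|<r$. If $z\neq y$, then $|\partial_t\theta|<1<|d_z\theta|_g$ there, contradicting Proposition 4 with $\psi=-\theta$. Hence $z=y$ and $|t-t_0|\le\eta+\kappa d(x,y)$. Letting $\eta\to0$ proves the claim.

Since $\kappa>1$ is arbitrary, $J_\varepsilon u=w(0)$ vanishes on $B(Z,T-\varepsilon)$. Letting $\varepsilon\to0$ gives $u=0$ on $B(Z,T)$. ∎

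## 3. Separating the geometry from the perturbation

Let $\iota:X\to L^2(M)$ be the inclusion and put $G=\iota(L^s+P)^{-1}\iota^*$. This operator is bounded on $L^2(M)$, satisfies $G=1_\Omega G1_\Omega$, and
$$\langle\Lambda f,h\rangle=\langle L^sf,h\rangle-\langle GL^sf,L^sh\rangle.\tag{3}$$
For a quantity $Q_j$ depending on $j=1,2$, write $[Q]=Q_1-Q_2$.

**Proposition 6.** *Let two geometries agree on an open set containing the open sets $W$ and $W'$. Let $G_j$ be any bounded operators on $L^2(M_j)$ with $G_j=0$ on $L^2(W)$ and $G_j^*=0$ on $L^2(W')$. Suppose that*
$$[\langle L^sf,h\rangle]=[\langle GL^sf,L^sh\rangle]\qquad\text{for all }f\in\mathcal D(W),\ h\in\mathcal D(W').\tag{4}$$
*Then for all such $f,h$ and all $t,r\in\mathbb R$,*
$$[\langle C(t)f,h\rangle]=0\qquad\text{and}\qquad[\langle GC(t)f,C(r)h\rangle]=0.$$

*Proof.* Fix $f,h$ and set
$$w(t)=[\langle C(t)f,h\rangle],\qquad k(t,r)=[\langle GC(t)f,C(r)h\rangle].$$
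These functions are bounded, continuous and even in each variable. By Lemma 5(a) and (c), there is $\varepsilon>0$ such that $w(t)=0$ for $|t|\le\varepsilon$, and $k(t,r)=0$ if $|t|\le\varepsilon$ or $|r|\le\varepsilon$. The Mellin transforms
$$\widehat w(a)=\int_\varepsilon^\infty\frac{w(t)}{t^{1+2a}}\,dt,\qquad\widehat k(a,b)=\int_\varepsilon^\infty\!\!\int_\varepsilon^\infty\frac{k(t,r)}{t^{1+2a}r^{1+2b}}\,dt\,dr$$
are holomorphic for $\operatorname{Re}a,\operatorname{Re}b>0$.

*Step 1: complex powers.* Put $\gamma(a)=-\frac2\pi\Gamma(1+2a)\sin\pi a$. Let $N\in\mathbb N_0$, $N<\operatorname{Re}a<N+1$ and $u\in\mathcal H^{2N+2}$. The Mellin transform of the cosine and the spectral theorem give
$$L^au=\gamma(a)\int_0^\infty\Big(C(t)u-\sum_{m=0}^N\frac{(-t^2L)^mu}{(2m)!}\Big)\frac{dt}{t^{1+2a}}.\tag{5}$$
The integral converges absolutely in $L^2$.

For integers $m\ge0$ we have $[\langle L^mf,h\rangle]=0$, $G_jL_j^mf=0$ and $G_j^*L_j^mh=0$. The Taylor terms in (5) therefore drop out, and
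$$[\langle L^af,h\rangle]=\gamma(a)\widehat w(a),\qquad[\langle GL^af,L^{\bar b}h\rangle]=\gamma(a)\gamma(b)\widehat k(a,b).\tag{6}$$
By continuity, (6) holds whenever $\operatorname{Re}a,\operatorname{Re}b>0$.

*Step 2: continuation in both slots.* Apply (4) to $L^mf$ and $L^lh$, with $m,l\in\mathbb N_0$. For $a=s+m$ and $b=s+l$ we get
$$\gamma(a+b-s)\,\widehat w(a+b-s)=\gamma(a)\gamma(b)\,\widehat k(a,b).$$
At these points $\sin\pi a\,\sin\pi b=\sin\pi s\,\sin\pi(a+b-s)\ne0$. Hence, for $a,b\in s+\mathbb N_0$,
$$\widehat k(a,b)=-\frac{\pi}{2\sin\pi s}\,\frac{\Gamma(1+2(a+b-s))}{\Gamma(1+2a)\Gamma(1+2b)}\,\widehat w(a+b-s).\tag{7}$$

Fix any $b$ with $\operatorname{Re}b\ge s$. Both sides of (7) are holomorphic in $a$ on $\operatorname{Re}a\ge s$. By Stirling's formula they are $O(|a|^{N}\varepsilon^{-2\operatorname{Re}a})$ there, for some $N=N(b)$. Their difference, multiplied by $a^{-N}\varepsilon^{2a}$, is thus bounded and holomorphic in this half-plane. If it vanishes on $s+\mathbb N$, it vanishes identically, because that set violates the Blaschke condition.

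Apply this first with $b\in s+\mathbb N_0$, and then with the roles of $a$ and $b$ exchanged. It follows that (7) holds for all $a,b$ with real parts at least $s$.

*Step 3: growth.* Take $a=\xi+i\tau$ and $b=\xi-i\tau$, where $\xi>s$ and $\tau\in\mathbb R$. By (6) and (7),
$$[\langle GL^{\xi+i\tau}f,L^{\xi+i\tau}h\rangle]=-\frac{2\,|\sin\pi(\xi+i\tau)|^2}{\pi\sin\pi s}\,\Gamma(1+4\xi-2s)\,\widehat w(2\xi-s).$$
The left side is bounded by $\sum_j\|G_j\|\,\|L_j^\xi f\|\,\|L_j^\xi h\|$, uniformly in $\tau$. The squared sine is unbounded as $\tau\to\infty$. Hence $\widehat w(2\xi-s)=0$ for every $\xi>s$. Uniqueness for the Mellin transform gives $w=0$, and then (7) gives $k=0$. ∎

## 4. Proof of Theorem 3

Distances to a few nearby points separate points locally, even when geodesics branch.

**Lemma 7.** *Take coordinates centred at $p\in M$ with $g(0)=I$. Suppose that $kx_i^k\to v_i$ as $k\to\infty$ along a sequence of integers, where $v_1,\dots,v_n$ is a basis of $\mathbb R^n$. Then for all large $k$ the map $R^k=(d(\cdot,x_i^k))_{i=1}^n$ is injective near $p$.*

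*Proof.* Let $x\ne y$ be near $0$, and let $\zeta:[0,\ell]\to M$ be a unit speed shortest path from $y$ to $x$. Put $m=\zeta(\ell/2)$, $e=m-y$ and $e'=x-m$. Since $g$ is Lipschitz, in the constant norm $g(m)$ we have
$$|e|=\tfrac\ell2+O(\ell^2),\qquad|e'|=\tfrac\ell2+O(\ell^2),\qquad|e+e'|=\ell+O(\ell^2).$$
The parallelogram law gives $|e-e'|=O(\ell^{3/2})$. So the difference quotients $V(t)=(\zeta(t)-y)/t$ satisfy $V(\ell/2)-V(\ell)=O(\ell^{1/2})$.

Apply this to each arc $\zeta|_{[0,2^{-l}\ell]}$ and sum over $l$. We find that $V(2^{-l}\ell)$ converges to a vector $v$ with
$$|v|_{g(y)}=1,\qquad v=(x-y)/\ell+O(\ell^{1/2}).$$

Suppose that $d(\cdot,x)$ is differentiable at $y$. Its derivative along $v$ is $-1$ and its gradient has length at most $1$, so its gradient is $-v$. Hence, for almost every $y$ near $0$,
$$\partial_yd(y,x)=\frac{y-x}{|y-x|}+O\big((|x|+|y|)^{1/2}\big).$$

Let $T$ be the invertible matrix with rows $-v_i/|v_i|$. On the ball $|y|<k^{-2}$ we have $\|DR^k-T\|_{L^\infty}\to0$. The Lipschitz constant of $y\mapsto R^k(y)-Ty$ on this ball thus tends to $0$, and $R^k$ is injective there for large $k$. ∎

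*Proof of Theorem 3.* **Step 1: a unitary operator.** Let $c=d\mu_1/d\mu_2$ on $O$. For $f\in C_c(O)$, equality of the kernels gives $e^{-tL_1}f=e^{-tL_2}(cf)$ on $O$. Letting $t\to0$ shows that $c=1$. Therefore
$$U:e^{-tL_1}f\mapsto e^{-tL_2}f,\qquad f\in L^2(O),\ t\ge0,$$
preserves inner products. By Lemma 5(d) and the spectral theorem, these vectors span dense subspaces. So $U$ extends to a unitary map $L^2(M_1)\to L^2(M_2)$, with $UL_1U^*=L_2$ and $U=\mathrm{id}$ on $L^2(O)$.

For real Borel functions $a_j$ on $M_j$, write $a_1\sim a_2$ if $Ua_1U^*=a_2$ as multiplication operators. By the spectral theorem, this is equivalent to $1_{\{a_1<r\}}\sim1_{\{a_2<r\}}$ for all $r$. The relation is preserved by composition with Borel functions, by products of bounded functions, and by pointwise limits.

If $Z_1,Z_2$ are open and $1_{Z_1}\sim1_{Z_2}$, then one is empty exactly when the other is. If they are nonempty, Lemma 5(d) and $UC_1(t)=C_2(t)U$ give
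$$d_1(\cdot,Z_1)\sim d_2(\cdot,Z_2).$$

**Step 2: matched points.** Call $x_1\in M_1$ and $x_2\in M_2$ *matched* if $d_1(\cdot,x_1)\sim d_2(\cdot,x_2)$. Passing to the limit in the last display gives a criterion:

> $(*)$ Suppose $Z_j^l$ are nonempty open sets with $1_{Z_1^l}\sim1_{Z_2^l}$, and $\sup_{z\in Z_j^l}d_j(z,x_j)\to0$ as $l\to\infty$ for $j=1,2$. Then $x_1$ and $x_2$ are matched.

In particular, each point of $O$ is matched with itself.

Let $(x_1,x_2)$ and $(y_1,y_2)$ be matched pairs. The sets $B(x_j,r)\cap B(y_j,r)$ are then empty for the same values of $r$. Hence $d_1(x_1,y_1)=d_2(x_2,y_2)$.

Limits of matched pairs are matched, and both manifolds are complete. So the matched pairs form the graph of a distance-preserving bijection $\Phi:D_1\to D_2$ between closed sets $D_j\supset O$.

**Step 3: every point is matched.** Suppose that $\operatorname{int}D_1\ne M_1$. Since $M_1$ is connected, there is an open coordinate ball $B\subset\operatorname{int}D_1$ with a boundary point $p_1\notin\operatorname{int}D_1$. As $D_1$ is closed, $p_1\in D_1$. Put $p_2=\Phi(p_1)$, and take coordinates centred at $p_j$ with $g_j(0)=I$.

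Choose a basis $v_1,\dots,v_n$ of vectors at $p_1$ pointing strictly into $B$. Then $x_i^k=v_i/k$ lies in $D_1$ for large $k$. In both charts $d_j(x,y)=(1+o(1))|x-y|$ as $x,y\to0$. Hence, along a subsequence, $k\Phi(x_i^k)\to v_i'$, with
$$|v_i'|=|v_i|,\qquad|v_i'-v_l'|=|v_i-v_l|.$$
The two families have the same Gram matrix, so the $v_i'$ also form a basis.

By Lemma 7 we can fix $k$ and $\eta>0$ such that
$$R_1=(d_1(\cdot,x_i^k))_i\qquad\text{and}\qquad R_2=(d_2(\cdot,\Phi x_i^k))_i$$
are injective on the compact balls $\overline B(p_1,\eta)$ and $\overline B(p_2,\eta)$, respectively. For $y\in B(p_1,\eta)$ put
$$Z_j^l=B(p_j,\eta)\cap\{|R_j-R_1(y)|_\infty<1/l\}.$$

These open sets are defined by the same conditions on distances to matched points, so $1_{Z_1^l}\sim1_{Z_2^l}$. Since $y\in Z_1^l$, both sets are nonempty. By compactness and injectivity, their closures decrease to single points, the first of which is $y$. By $(*)$, $y\in D_1$.

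Thus $B(p_1,\eta)\subset D_1$, a contradiction. Hence $D_1=M_1$, and by symmetry $D_2=M_2$.

**Step 4: measure and regularity.** The Borel sets $E$ with $1_E\sim1_{\Phi(E)}$ form a $\sigma$-algebra containing all balls, hence all Borel sets. For relatively compact $E\subset E'$ we get $U1_E=1_{\Phi(E)}U1_{E'}$. So there is $\omega\in L^2_{\rm loc}(M_2)$ with
$$Uu=\omega\cdot(u\circ\Phi^{-1})$$
for all bounded compactly supported $u$. Also $\omega=1$ on $O$.

Take $u\in C_c^\infty(M_1)$ equal to $1$ on a given ball $B$. Then $Uu\in\operatorname{Dom}L_2$. On $\Phi(B)$ we have $Uu=\omega$ and $L_2Uu=UL_1u=0$. Thus $\omega\in H^2_{\rm loc}$ and $L_2(\omega-1)=0$ on $M_2$, and unique continuation gives $\omega=1$. So $U^*u=u\circ\Phi$, and unitarity shows that $\Phi$ preserves the measures.

For $u\in C_c^\infty(M_2)$, the function $L_1(u\circ\Phi)=(L_2u)\circ\Phi$ is bounded, so $u\circ\Phi\in C^1$. Hence $\Phi$ is $C^1$, and likewise $\Phi^{-1}$. Since $\Phi$ preserves distances, $\Phi^*g_2=g_1$. For smooth geometries, $u\circ\Phi$ lies in the domain of every power of $L_1$, so $\Phi$ is smooth. ∎

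## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By (3), Proposition 6 applies. For $\lambda>0$, define a bounded self-adjoint operator on $L^2(O)$ by
$$T_\lambda f=\big((L_1+\lambda)^{-1}f\big)\big|_O-\big((L_2+\lambda)^{-1}f\big)\big|_O.$$
Every function $T_\lambda f$ solves $(L+\lambda)v=0$ in $O$.

Take the Laplace transform in $t$ of the first conclusion of Proposition 6. With Lemma 5(b), it shows that $T_\lambda f=0$ on $W'$ for $f\in L^2(W)$. If $W=W'=O$, this says that $T_\lambda=0$. If $O$ is connected, unique continuation gives $T_\lambda f=0$ for these $f$. By self-adjointness, $T_\lambda h=0$ on $W$ for every $h\in L^2(O)$, and unique continuation again gives $T_\lambda=0$.

Stieltjes transforms determine measures. So the spectral measures of $L_1$ and $L_2$ agree on $L^2(O)\times L^2(O)$, and the heat kernels agree on $O\times O$. Theorem 3 gives $\Phi$ satisfying (2). Use the unitary map $\Phi^*$ to identify the two $L^2$ spaces, so that $L_1=L_2$.

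The second conclusion of Proposition 6 now reads
$$\langle(G_1-G_2)C(t)f,C(r)h\rangle=0,\qquad f\in\mathcal D(W),\ h\in\mathcal D(W'),\ t,r\in\mathbb R.$$
This takes the place of the Alessandrini identity in [CMRU]. The place of Runge approximation is taken by Lemma 5(b) and (d): the vectors in each slot span a dense subspace of $L^2(M)$. Hence $G_1=G_2$.

The inclusion $\iota_j$ is injective, so $\iota_j^*$ has dense range in $X_j^*$. By (1), $X_j$ is the closure of $\operatorname{Ran}G_j$ in $\mathcal H^\sigma$. Thus $X_1=X_2$. By Lemma 5(b), $\overline\Omega_j$ is the smallest closed set supporting all elements of $X_j$, so $\overline\Omega_1=\overline\Omega_2$. Finally, the operators $(L^s+P_j)^{-1}$ agree on the dense set $\operatorname{Ran}\iota^*$. Therefore $P_1=P_2$. ∎

For differential operators on smooth geometries, the individual coefficients follow as in [CMRU]. One tests with $u$ equal to $x^\alpha$ near $\operatorname{supp}v$ and argues by induction on $|\alpha|$.

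When $0<s<1$, formula (3) makes sense for $f,h\in H^2_{\rm comp}(M\setminus\overline\Omega)$ and is continuous in the $\mathcal H^2$ norm. Data on $C_c^\infty$ and data on $\mathcal D$ are then equivalent.

**Proposition 8.** *Let $0<s<1$ and let $W$ be an open set disjoint from $\Omega$. Then $f\mapsto\Lambda f|_W$ maps $C_c^\infty(W)$ into $L^2_{\rm loc}(W)$, and this map determines $g|_W$.*

*Proof.* Let $K\subset W$ be compact. By (5) and Lemma 5(a), $\|1_\Omega L^sf\|\le C_K\|f\|$ for $f\in\mathcal H^2$ supported in $K$. By (3), $\Lambda-L^s$ therefore extends to a continuous map $L^2_{\rm comp}(W)\to L^2_{\rm loc}(W)$.

For real $\psi\in C_c^\infty(W)$ put $L_\tau=\tau^{-2}e^{-i\tau\psi}Le^{i\tau\psi}$. For $\chi\in C_c^\infty(M)$ we have $L_\tau\chi\to|d\psi|_g^2\chi$ in $L^2$ as $\tau\to\infty$. So $L_\tau$ converges to multiplication by $|d\psi|_g^2$ in the strong resolvent sense. Since $\lambda^s/(1+\lambda)$ is bounded and continuous on $[0,\infty)$,
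$$L_\tau^s\chi=L_\tau^s(1+L_\tau)^{-1}(1+L_\tau)\chi\longrightarrow|d\psi|_g^{2s}\chi.$$
For $\chi\in C_c^\infty(W)$ we conclude that
$$\tau^{-2s}e^{-i\tau\psi}\Lambda(e^{i\tau\psi}\chi)\longrightarrow|d\psi|_g^{2s}\chi\quad\text{in }L^2_{\rm loc}(W).$$
This determines $g|_W$. ∎

Consequently, if $L_j=-\Delta_{g_j}$, $0<s<1$ and $W=W'=O$, equality of these maps gives the conclusion of Theorem 1 without assuming that the metrics agree on $O$.

*Proof of Corollary 2.* The geometries $(\mathbb R^n,A_j^{-1},dx)$ are complete, and (1) holds with $\sigma=s$ by the Fredholm alternative. In case 1, Proposition 8 gives $A_1=A_2$ on $O$. So Theorem 1 applies in both cases.

The identities (2) say that $\Phi$ fixes $O$, preserves volume and transforms $A_1$ into $A_2$. Since $X_j$ is dense in $L^2(\Omega_j)$, the sets $\Phi(\Omega_1)$ and $\Omega_2$ agree up to a null set, and equality of the forms gives $q_2\circ\Phi=q_1$ a.e. ∎

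**Remark 9.** For disjoint $W,W'$, it is not enough that the geometries agree on $W\cup W'$. Let $N$ be a smooth sphere of revolution with metric $dr^2+\varrho(r)^2d\theta^2$, $0\le r\le1$. Suppose that $\varrho(r)=\varrho(1-r)$ for $r<\delta$, but not for all $r$. Let $F(r,\theta)=(1-r,\theta)$.

On $S^1\times N$ take $g_1=dx^2+g_N$, $g_2=dx^2+F^*g_N$ and $L_j=-\Delta_{g_j}$. Take $P=0$, $\sigma=s$ and $\Omega=I\times N$. Put $W=J\times\{r<\delta\}$ and $W'=J\times\{r>1-\delta\}$, where $I,J$ are disjoint open arcs.

Choose an eigenbasis $\phi=R(r)e^{im\theta}$ of $N$ with $R$ real. Uniqueness of the regular solution at a pole gives $R(1-r)=cR(r)$ for $r<\delta$. Hence $\phi(y)\overline{\phi(y')}=\phi(Fy)\overline{\phi(Fy')}$ for $y,y'$ in opposite caps. Separation of variables then shows that the two DN maps agree from $W$ to $W'$. But an isometry fixing $W$ would fix the meridians issuing from it, forcing $\varrho(r)=\varrho(1-r)$ for all $r$. For the wave equation with disjoint data, Ylinen [Y] constructs pairs that are not isometric at all.

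## 6. Proof of Proposition 4

We follow Tataru's method [T]; see also [LL]. The metric is differentiated only once.

**The weight.** We may assume that $w$ is real. Write $z=(t,x)$. After normalizing $\psi$ and the coordinates, we have $z_0=0$, $g(0)=I$ and $\psi=at+x_1+O(|z|^2)$ with $|a|<1$. Fix $K>0$ such that $at+x_1\le\frac K2|z|^2$ on $\operatorname{supp}w$ near $0$.

For $\lambda\ge1$ put $b=\lambda a^2+2K$ and
$$\alpha(t)=at-\tfrac b2t^2,\qquad\beta(x)=x_1+\tfrac\lambda2x_1^2-K|x|^2,\qquad\phi=\alpha+\beta.$$
In a neighbourhood of $0$ depending on $\lambda$,
$$\phi=(at+x_1)\big(1+\tfrac\lambda2(x_1-at)\big)-K|z|^2\le-\tfrac K4|z|^2\quad\text{on }\operatorname{supp}w.\tag{8}$$
Fix $c>1$ with $ca^4<1$, and set
$$\varphi=\alpha/c+\beta,\qquad\mathcal P_\tau=-e^{\tau\varphi}(c^2\partial_t^2+L)e^{-\tau\varphi}.$$
All norms below are those of $L^2(dz)$.

**Step 1: a Carleman estimate.** We claim that, for suitable $\lambda$ and $r>0$ and all large $\tau$,
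$$\tau^3\|v\|^2\le C\big(\|\mathcal P_\tau v\|^2+\tau\|\partial_tv\|^2\big)\tag{9}$$
for real $v\in H^2$ supported in $\{|z|<4r\}$. By density we may take $v$ smooth.

Let $B=\operatorname{diag}(-c^2,g^{-1})$, and let $\nabla$ denote the coordinate gradient in $z$. Define the vector field $Y=B\nabla\varphi$ and the function $m=B\nabla\varphi\cdot\nabla\varphi$. Put
$$Sv=\operatorname{div}(B\nabla v)+\tau^2mv,\qquad\mathcal N=\|\nabla v\|^2+\tau^2\|v\|^2.$$
Then $\|\mathcal P_\tau v-(Sv-2\tau Yv)\|^2\le C_\lambda\mathcal N$.

Take $r\le\lambda^{-2}$, small enough that (8) holds for $|z|<4r$. In this step, constants without a subscript are independent of $\lambda$. The Hessian $\varphi''$ is constant and $Y(0)=(-ca,e_1)$. With $\kappa=\operatorname{tr}(B(0)\varphi'')$, we have almost everywhere
$$DY=B\varphi''+O(1),\qquad\operatorname{div}Y=\kappa+O(1),$$
$$Ym=2\varphi''(Y,Y)+O(1)=2\lambda(1-ca^4)+O(1).$$
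Integration by parts, which needs only first derivatives of $B$, $Y$ and $m$, gives
$$-\langle Sv,Yv\rangle=\int\varphi''(B\nabla v,B\nabla v)\,dz+\lambda(1-ca^4)\tau^2\|v\|^2+\frac\kappa2\langle Sv,v\rangle+O(\mathcal N).$$

The integrand is at least $-C_\lambda|\partial_tv|^2-C|\nabla v|^2$. The identity $\langle Sv,v\rangle=\int(\tau^2mv^2-B\nabla v\cdot\nabla v)\,dz$ gives
$$\mathcal N\le C\big(\tau^2\|v\|^2+\|\partial_tv\|^2+\|Sv\|\,\|v\|\big).$$
We can therefore fix $\lambda$ so large that
$$-\langle Sv,Yv\rangle\ge\mathcal N-C_\lambda\big(\|\partial_tv\|^2+\|Sv\|\,\|v\|\big).$$
It follows that
$$\|Sv-2\tau Yv\|^2\ge\|Sv\|^2-4\tau\langle Sv,Yv\rangle\ge4\tau\mathcal N-4C_\lambda\tau\|\partial_tv\|^2-4C_\lambda^2\tau^2\|v\|^2.$$
This proves (9) for large $\tau$.

**Step 2: Gaussian smoothing in time.** Put $\varepsilon=(c-1)/b$. Let $Q$ be convolution in $t$ with $(\tau/2\pi\varepsilon)^{1/2}e^{-\tau t^2/2\varepsilon}$, that is, the Fourier multiplier $e^{-\varepsilon\omega^2/2\tau}$. From $Qt=(t+\frac\varepsilon\tau\partial_t)Q$ we get
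$$Q(\partial_t-\tau\alpha')=(c\,\partial_t-\tau\alpha')Q.$$

Let $u=\chi w$, where $\chi\in C_c^\infty(\{|z|<r\})$ equals $1$ near $0$. Put $v=Q(e^{\tau\phi}u)$. Since $L$ does not depend on $t$,
$$\mathcal P_\tau v=-Q\big(e^{\tau\phi}(\partial_t^2+L)u\big).$$

Below, $\delta>0$ may decrease from line to line. The function $(\partial_t^2+L)u$ is supported in $\operatorname{supp}w$ and away from $0$. So (8) gives $\|\mathcal P_\tau v\|=O(e^{-\delta\tau})$. By (8) we also have $\|e^{\tau\phi}u\|_{H^1}=O(\tau)$. The Gaussian decay of the kernel then shows that $v$ and $\partial_tv$ are $O(e^{-\delta\tau})$ in $L^2(\{|t|\ge2r\})$.

Apply (9) to $\theta(t)v$, where $\theta$ is smooth, $\theta=1$ for $|t|\le2r$ and $\theta=0$ for $|t|\ge3r$. This yields
$$\tau^3\|v\|^2\le C\tau\|\partial_tv\|^2+O(e^{-\delta\tau}).$$
Splitting the time frequencies at $|\omega|=\eta\tau$ gives
$$\|\partial_tv\|\le\eta\tau\|v\|+O(\tau e^{-\varepsilon\eta^2\tau/2}).$$
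Choosing $\eta>0$ small, we obtain $\|v\|=O(e^{-\delta\tau})$.

**Step 3: removing the smoothing.** Let $F$ have Fourier transform in $C_c^\infty(\mathbb R^{1+n})$. The entire function
$$\Psi(\zeta)=\int e^{\zeta\phi}uF\,dz$$
is bounded for $\operatorname{Re}\zeta\ge0$, by (8). The norms $\|Q^{-1}F\|$ are bounded for $\tau\ge1$, so
$$\Psi(\tau)=\int v\,Q^{-1}F\,dz=O(e^{-\delta\tau}).$$
By the Phragmén–Lindelöf principle in the first and fourth quadrants, $e^{\delta\zeta}\Psi(\zeta)$ is bounded for $\operatorname{Re}\zeta\ge0$.

By the Paley–Wiener theorem, the push-forward of $uF\,dz$ under $\phi$ is supported in $(-\infty,-\delta]$. Hence $\int(\phi+\delta)_+\,uF\,dz=0$. Such functions $F$ are dense in $L^2$, so $u=0$ on $\{\phi>-\delta\}$. Thus $w$ vanishes near $0$. ∎
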